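\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\cC{{\mathcal C}} \def\cN{{\mathcal N}} \def\cS{{\mathcal S}} \def\cB{{\mathcal B}}
\def\eps{\varepsilon} \def\id{\mathrm{id}} \def\Var{\operatorname{Var}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{clai}{Claim}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\title{Density and non-density of $C^r$ conjugacy classes of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $C^2$ conjugacy class is $C^2$-dense among the circle diffeomorphisms with a given irrational rotation number. For each integer $r\geq 3$, the corresponding $C^r$ statement is true when the irrationality exponent of the rotation number is less than $r$, and false when it is greater than $r$.
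\end{abstract}

\section{Introduction}

An irrational rotation number determines the topological dynamics of a sufficiently smooth circle diffeomorphism: Poincar\'e obtained a semiconjugacy to the rotation, and Denjoy showed that in class $C^2$ it is a conjugacy. The differentiable classification is much finer. By the work of Arnold \cite{Ar}, Herman \cite{He}, Yoccoz \cite{Yo1} and Katznelson and Ornstein \cite{KO1}, the conjugacy is differentiable when the rotation number is Diophantine and the map is smooth enough. Without these assumptions it may be singular.

Let $\alpha$ be irrational, and let $F^r_\alpha$ be the space of $C^r$-diffeomorphisms with rotation number $\alpha$, endowed with the $C^r$-topology. It is divided into the classes $\cC^r(f)=\{hfh^{-1},\ h\in \mathrm{Diff}^r_+(S^1)\}$. Bonatti and Guelman \cite{BG} proved that $\cC^1(f)$ is dense in $F^1_\alpha$ for every $f\in F^1_\alpha$. This raises the following question.

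\begin{ques}\label{q}
For which $r$ and $\alpha$ is every class $\cC^r(f)$ dense in $F^r_\alpha$?
\end{ques}

The main issue is whether the conjugates of $f$ accumulate on the rotation $R_\alpha$. Beyond the case $r=1$ (see also \cite{Na1}), the following was known.
\begin{itemize}
\item For $f$ of class $C^2$, Herman \cite{He} obtained convergence to $R_\alpha$ in the weaker $C^{1+bv}$ sense. Navas \cite{Na2} extended this to absolutely continuous derivatives and to abelian groups, and deduced the density of each class in that topology.
\item Convergence in the $C^2$-topology was known when $f$ is $C^1$-conjugate to $R_\alpha$, see \cite{He} and \cite[Theorem 4]{Na2}. The general $C^2$ case is left open in \cite{Na2}, and is Question 1 of Eynard-Bontemps and Navas \cite{EN1}.
\item For $r=\infty$, convergence to $R_\alpha$ has been announced by Avila and Krikorian (unpublished, see \cite{EN2}). Density then follows from Yoccoz's theorem \cite{Yo2} that the smooth conjugates of $R_\alpha$ are dense in $F^\infty_\alpha$. A version in finite regularity, with a loss of derivatives, is suggested in \cite{EN2}.
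\end{itemize}

We first settle the case $r=2$.

\begin{theo}\label{t.C2}
For every irrational $\alpha$ and every $f\in F^2_\alpha$, the class $\cC^2(f)$ is dense in $F^2_\alpha$ for the $C^2$-topology.
\end{theo}

In higher regularity the answer depends on arithmetic.

\begin{theo}\label{t.Cr}
Let $r\geq3$ be an integer and let $\alpha$ be irrational.
\begin{itemize}
\item[(a)] Suppose that there are $c>0$ and $\tau<r$ with $|\alpha-p/q|\geq cq^{-\tau}$ for all $p/q$. Then $\cC^r(f)$ is dense in $F^r_\alpha$ for every $f\in F^r_\alpha$.
\item[(b)] Suppose that there is $C$ with $|\alpha-p/q|\leq Cq^{-r}$ for infinitely many $p/q$. Then there are $f\in F^r_\alpha$ and a $C^r$-neighborhood of $R_\alpha$ which contains no diffeomorphism $C^1$-conjugate to $f$.
\end{itemize}
\end{theo}

Item (b) applies to every Liouville number, for every $r\geq 3$. Together with \cite{BG}, these results give the exact range of finite regularities in which the theorem of Bonatti and Guelman holds.

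\begin{coro}
Let $r\geq1$ be an integer. Every class $\cC^r(f)$ is dense in $F^r_\alpha$ for every irrational $\alpha$ if and only if $r\leq2$.
\end{coro}

The only case of Question~\ref{q} with integer $r$ that we leave undecided is the one where $r\geq 3$, the irrationality exponent of $\alpha$ equals $r$, and $q^{r-1}\operatorname{dist}(q\alpha,\ZZ)\to\infty$.

Bonatti and Guelman also asked about the density of conjugacy classes of commuting pairs, in class $C^1$. We answer the $C^2$ version of that question. Theorem~\ref{t.C2} is the case $d=1$ of the following statement.

\begin{theo}\label{t.comm}
Let $(f_1,\dots,f_d)$ and $(g_1,\dots,g_d)$ be two families of commuting $C^2$-diffeomorphisms with $\rho(f_i)=\rho(g_i)$ for all $i$. Assume that one of these rotation numbers is irrational. Then there are $C^2$-diffeomorphisms $h_n$ such that $h_nf_ih_n^{-1}\to g_i$ in the $C^2$-topology, for every $i$.
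\end{theo}

\subsection{Idea of the proof and organization of the paper}

Section~\ref{s.geom} contains the classical estimates on orbit segments. Section~\ref{s.C2} deals with the class $C^2$. To approach the rotation we use the conjugacies of Navas \cite{Na1,Na2}, whose derivatives are geometric means of the $Df^k$. What was missing in \cite{Na2} is a lower bound for these derivatives. We observe that, at closest return times, the normalized geometric mean is comparable to the arithmetic mean. To go from the rotation to a prescribed action, we regularize the topological conjugacy by a convolution at a suitable scale.

Theorem~\ref{t.Cr}(a) is proved in Section~\ref{s.dioph}, by showing that $D^rf^k$ grows sublinearly.

For Theorem~\ref{t.Cr}(b) we attach an \emph{energy} $G_n$ to the $n$-th orbit segment. It measures how unevenly the points are spaced, and a $C^1$-conjugacy changes it by a bounded factor only. Near the rotation, the energy stays within a bounded factor until $\alpha$ has a very good rational approximation, at which time it is at most raised to the power $r-1$, up to a factor depending on $\alpha$. A small perturbation can realize this maximal growth. Since $r-1>1$, an initial advantage over all the maps near $R_\alpha$ is amplified at each such time, although the perturbations become smaller and smaller. Section~\ref{s.main} carries out this comparison, Section~\ref{s.upper} proves the upper bound, and Section~\ref{s.pert} builds the perturbations.

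\section{Geometry of orbit segments}\label{s.geom}

\subsection{Notation and Denjoy estimates}

Diffeomorphisms preserve the orientation and are identified with their lifts. The lift of $f\in F^r_\alpha$ has translation number $\alpha\in(0,1)$. We write $\|\cdot\|$ for the uniform norm and $\|u\|_r=\max_{j\leq r}\|D^ju\|$. As $\mathrm{Diff}^r_+(S^1)$ is a topological group, the closure of a conjugacy class is invariant under conjugacy. The operators $\cN f=D\log Df$ and $\cS f=D\cN f-\frac12(\cN f)^2$ satisfy
$$\cN(fg)=(\cN f\circ g)Dg+\cN g,\qquad \cS(fg)=(\cS f\circ g)(Dg)^2+\cS g.$$

Let $p_n/q_n$ be the convergents of $\alpha$; we always take $n\geq3$. Put $\alpha_n=|q_n\alpha-p_n|$ and $\theta_n=\alpha_{n+1}/\alpha_n$. Recall that $1/(2q_{n+1})<\alpha_n<1/q_{n+1}$ and $\alpha_n>2\alpha_{n+2}$.

Let $f\in F^2_\alpha$, let $\mu$ be its invariant probability, and let $V=\Var\log Df$. We denote by $I_n(x)$ the arc of $\mu$-measure $\alpha_n$ between $x$ and $f^{q_n}(x)$, and we set
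$$m_n(x)=|I_n(x)|,\qquad M_n=\max m_n,\qquad \hat I_n(x)=I_n(x)\cup I_n(f^{-q_n}x).$$
We use the following classical facts \cite{He}.
\begin{itemize}
\item $\int m_n\,d\mu=\alpha_n$.
\item The arcs $f^kI_n(x)$, $0\leq k<q_{n+1}$, and $f^jI_{n+1}(x)$, $0\leq j<q_n$, tile the circle. Their endpoints are the $f^i(x)$, $0\leq i<q_n+q_{n+1}$.
\item The orbit segment $x,\dots,f^{q_{n+1}-1}(x)$ defines a partition $\xi_n(x)$. Each atom is one of the arcs $f^kI_n(x)$, possibly with one adjacent arc $f^jI_{n+1}(x)$ attached. Hence the arcs $f^k\hat I_n(x)$, $0\leq k<q_{n+1}$, cover the circle.
\item (Denjoy) $\|\log Df^{q_n}\|\leq V$, and for $0\leq k\leq q_{n+1}$ the variation of $\log Df^k$ on $I_n(x)$ is at most $V$.
\end{itemize}

We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. In this section the constants depend only on an upper bound for $V$ and on the exponents involved.

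\begin{lemm}\label{l.denjoy}
\begin{enumerate}
\item For $y\in\hat I_n(x)$ and $0\leq k\leq2q_{n+1}$, one has $m_n(y)\asymp m_n(x)$ and $Df^k(y)\asymp Df^k(x)\asymp m_n(f^kx)/m_n(x)$.
\item $|J|\asymp m_n(y)$ for $y\in J\in\xi_n(x)$. For $a\geq1$,
$$\sum_{0\leq k<q_{n+1}}m_n(f^kx)^a\asymp\sum_{J\in\xi_n(x)}|J|^a\asymp\int m_n(y)^{a-1}dy.$$
\item There is $\lambda<1$, depending only on the bound for $V$, with $m_{n+j}\lesssim\lambda^jm_n$ for $j\geq0$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Denjoy's inequality, $I_n(x)$ and $I_n(f^{\pm q_n}x)$ have comparable lengths. This and the distortion bound give item 1. An atom $J$ satisfies $f^kI_n(x)\subset J\subset\hat I_n(f^{k+q_n}x)$ for some $k$, whence item 2. Finally $I_{n+1}(x)\subset\hat I_n(x)$, and $I_n(x)$ contains $I_{n+2}(x)$ and $f^{q_{n+2}}I_{n+2}(x)$. Thus $m_{n+1}\lesssim m_n$ and $m_n\geq(1+e^{-V})m_{n+2}$.
\end{proof}

\subsection{The energy of an orbit segment}

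Given $r\geq3$, we put $s=r-1\geq2$. Let $U_n$ be the function equal to $|J|/\mu(J)$ on each atom $J\in\xi_n(x)$. The \emph{energy} of the orbit segment is
$$G_n=G_n(f,x)=\sum_{J\in\xi_n(x)}|J|^s\mu(J)^{1-s}=\int U_n^s\,d\mu=\int U_n(y)^{s-1}dy.$$
It depends only on $\alpha$ and on the points of the segment. It is nondecreasing in $n$, by Jensen's inequality. If $h$ is a $C^1$-diffeomorphism, then
\begin{equation}\label{e.inv}
G_n(f,x)\leq\|Dh^{-1}\|^s\,G_n(hfh^{-1},h(x)).
\end{equation}
We also set
$$A_n=\sum_{J\in\xi_n(x)}|J|^s,\qquad B_n=\frac{\alpha_n^s}{\alpha_{n+1}}.$$
Since $\alpha_n\leq\mu(J)\leq2\alpha_n$ for every atom, we have
\begin{equation}\label{e.AG}
A_n\asymp\alpha_n^{s-1}G_n,\qquad A_n/\theta_n\asymp G_nB_n,\qquad M_n^s\lesssim A_n\lesssim M_n^{s-1}.
\end{equation}

\section{Conjugacy classes in the $C^2$-topology}\label{s.C2}

In this section we fix $f\in F^2_\alpha$ and prove two approximation results, which together give Theorem~\ref{t.comm}.

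\begin{prop}\label{p.to}
There are $C^2$-diffeomorphisms $h_n$ such that $h_ngh_n^{-1}\to R_{\rho(g)}$ in the $C^2$-topology, for every $C^2$-diffeomorphism $g$ commuting with $f$.
\end{prop}

\begin{prop}\label{p.from}
There are $C^\infty$-diffeomorphisms $k_n$ such that $k_nR_{\rho(g)}k_n^{-1}\to g$ in the $C^2$-topology, for every $C^2$-diffeomorphism $g$ commuting with $f$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{t.comm} and \ref{t.C2}]
We may assume that $\rho(f_1)$ is irrational. By Proposition~\ref{p.to}, the closure of the conjugacy class of $(f_i)$ contains $(R_{\rho(f_i)})$, hence all the smooth conjugates of this family. By Proposition~\ref{p.from} applied to $g_1$, it contains $(g_i)$.
\end{proof}

\subsection{Arithmetic and geometric means: proof of Proposition~\ref{p.to}}

Write $q=q_{n+1}$ and
$$u_n=\frac1q\sum_{k=0}^{q-1}Df^k,\qquad v_n=\Big(\prod_{k=0}^{q-1}Df^k\Big)^{1/q}.$$
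Define the $C^2$-diffeomorphism $h_n$ by $h_n(0)=0$ and $Dh_n=v_n/\int v_n$.

\begin{lemm}\label{l.means}
$Dh_n\asymp u_n$, uniformly in $n$.
\end{lemm}

\begin{proof}
Given $x,y\in S^1$, write $y=f^j(z)$ with $z\in\hat I_n(x)$ and $0\leq j<q$. For $0\leq k<q$, Lemma~\ref{l.denjoy} and Denjoy's inequality give
$$Df^k(y)=\frac{Df^{k+j}(z)}{Df^j(z)}\asymp\frac{Df^{k+j}(x)}{Df^j(x)}\asymp\frac{Df^{(k+j)\bmod q}(x)}{Df^j(x)}.$$
Up to bounded factors, the list $(Df^k(y))_{k<q}$ is therefore a multiple of a permutation of the list $(Df^k(x))_{k<q}$. Hence $v_n(y)/u_n(y)\asymp v_n(x)/u_n(x)$. So $v_n\asymp\kappa_nu_n$ for some number $\kappa_n$. As $\int u_n=1$, we get $\kappa_n\asymp\int v_n$.
\end{proof}

Let $\nu_{n,x}$ be the probability measure proportional to $\sum_{k<q}Df^k(x)\delta_{f^k(x)}$. The next lemma is a form of the uniqueness of automorphic measures, due to Douady and Yoccoz \cite{DY}.

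\begin{lemm}\label{l.leb}
For every continuous $\psi$, $\int\psi\,d\nu_{n,x}\to\int\psi(y)dy$ uniformly in $x$.
\end{lemm}

\begin{proof}
Let $\nu$ be a weak limit of measures $\nu_{n_i,x_i}$ with $n_i\to\infty$. By Lemma~\ref{l.denjoy}, $\sum_{k<q}Df^k(x)\asymp1/m_n(x)$, and for continuous $\psi\geq0$,
$$\int\psi\,d\nu_{n,x}\lesssim\sum_{k<q}\psi(f^kx)\,m_n(f^kx)\leq\int\psi(y)dy+o(1).$$
Thus $\nu$ has a bounded density $w$. Moreover
$$\int\big((\psi\circ f)Df-\psi\big)d\nu_{n,x}=\frac{\psi(f^qx)Df^q(x)-\psi(x)}{\sum_{k<q}Df^k(x)}=O(M_n).$$
In the limit this gives $w\circ f^{-1}=w$ almost everywhere. A $C^2$-diffeomorphism with irrational rotation number is ergodic for the Lebesgue measure (Herman and Katok, see \cite[Ch.~VII]{He}). Hence $w=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.to}]
Let $g$ commute with $f$, and let $g_n=h_ngh_n^{-1}$. From $(Df^k\circ g)Dg=(Dg\circ f^k)Df^k$ we obtain
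$$\log Dg_n\circ h_n=\frac1q\sum_{k<q}\log Dg\circ f^k.$$
Differentiating,
$$\cN g_n(h_n(x))=\frac{u_n(x)}{Dh_n(x)}\int\cN g\,d\nu_{n,x}.$$
Since $\int\cN g(y)dy=0$, the two lemmas show that $\|\cN g_n\|\to0$. The functions $\log Dg_n$ and $g_n-R_{\rho(g)}$ each vanish at some point, so $\|g_n-R_{\rho(g)}\|_2\to0$.
\end{proof}

\subsection{Smoothing the conjugacy: proof of Proposition~\ref{p.from}}

Let $\varphi$ be a homeomorphism with $f\varphi=\varphi R_\alpha$. If $g$ commutes with $f$, then $\varphi^{-1}g\varphi$ commutes with $R_\alpha$. Hence $g\varphi=\varphi R_\beta$, where $\beta=\rho(g)$.

We use Herman's theorem that $\|\log Df^{q_n}\|\to0$ for $f\in F^2_\alpha$ (\cite{He}; see also \cite[Corollary 2]{Na2}). Choose $L_n\to\infty$ such that $L_n\|\log Df^{q_n}\|\to0$ and $L_nM_n\to0$. Put $t=L_n\alpha_n$, which tends to $0$. Let $K\geq0$ be a smooth function supported in $[-1,1]$ with integral $1$, and set
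$$k_n(y)=\int K(w)\varphi(y+tw)\,dw.$$
As $\varphi$ is strictly increasing, $k_n$ is a smooth diffeomorphism. It tends uniformly to $\varphi$, so $g_n=k_nR_\beta k_n^{-1}$ tends uniformly to $g$.

Fix $y$, and put $x=\varphi(y)$ and $\ell=L_nm_n(x)$. All the estimates below are uniform in $y$. The intervals $\varphi[y+j\alpha_n,y+(j+1)\alpha_n]$, $|j|\leq L_n+1$, are images of $I_n(x)$ by $O(L_n)$ iterates of $f^{\pm q_n}$. They therefore have length $m_n(x)(1+o(1))$. By monotonicity,
$$\varphi(y+tw)=x+\ell\psi(w),\qquad\text{with }\psi(w)=w+o(1)\text{ on }[-1,1].$$
Applying $g$,
$$\varphi(y+\beta+tw)=g(x)+Dg(x)\ell\psi(w)+\tfrac12D^2g(x)\ell^2w^2+o(\ell^2).$$
Let $a=-\int\psi\,DK=1+o(1)$ and $b=\int\psi\,D^2K=o(1)$. Differentiating the convolution, and using $\int w^2D^2K(w)dw=2$, we get
\begin{align*}
tDk_n(y)&=\ell a,& tDk_n(y+\beta)&=Dg(x)\ell a+O(\ell^2),\\
t^2D^2k_n(y)&=\ell b,& t^2D^2k_n(y+\beta)&=Dg(x)\ell b+D^2g(x)\ell^2+o(\ell^2).
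\end{align*}
Hence $Dg_n(k_n(y))=Dk_n(y+\beta)/Dk_n(y)=Dg(x)+o(1)$, and
$$D^2g_n(k_n(y))=\frac{D^2k_n(y+\beta)Dk_n(y)-Dk_n(y+\beta)D^2k_n(y)}{Dk_n(y)^3}=D^2g(x)+o(1).$$
Since $k_n(y)-x\to0$, the proposition follows.\qed

\section{Diophantine rotation numbers}\label{s.dioph}

The aim of this section is to deduce Theorem~\ref{t.Cr}(a) from the linearization theorems and the following statement.

\begin{prop}\label{p.dioph}
Let $r\geq3$ and $0<\gamma<1$. If $f\in F^r_\alpha$ is conjugate to $R_\alpha$ by a $C^{1+\gamma}$-diffeomorphism, then $R_\alpha$ is in the $C^r$-closure of $\cC^r(f)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.Cr}(a)]
Katznelson and Ornstein \cite{KO1} proved that, if $|\alpha-p/q|\geq cq^{-\tau}$ and $r>\tau$, every $f\in F^r_\alpha$ is conjugate to $R_\alpha$ by a diffeomorphism of class $C^{r+1-\tau-\eps}$ for all small $\eps>0$. So the closure of $\cC^r(f)$ contains $R_\alpha$ and its smooth conjugates. As $\alpha$ is Diophantine, these fill $F^\infty_\alpha$ \cite{Yo1}. Finally $F^\infty_\alpha$ is dense in $F^r_\alpha$ \cite{He}.
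\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.dioph}]
Here the constants depend on $f$. The invariant measure has a positive $C^\gamma$ density $w$, and $(w\circ f^k)Df^k=w$. Thus the functions $\log Df^k$ are bounded in $C^\gamma$. Put
$$T_k=\frac{D^rf^k}{w^{r-1}Df^k},\qquad t_k=1+\max_{i\leq k}\|T_i\|.$$

\begin{clai}
$t_k=o(k)$.
\end{clai}

By the interpolation inequalities, $\|D^jf^i\|\lesssim t_k^{(j-1-\gamma)/(r-1-\gamma)}$ for $2\leq j\leq r$ and $i\leq k$. In the Fa\`a di Bruno formula for $D^r(f^i\circ f^j)$, two terms contain a derivative of order $r$. Every other term contains at least two factors of order $\geq2$, and the orders, each diminished by $1$, add up to $r-1$. With $\kappa=\gamma/(r-1-\gamma)$, we obtain
\begin{equation}\label{e.cocycle}
T_{i+j}=T_i\circ f^j+T_j+O(t_k^{1-\kappa})\qquad(i,j\leq k).
\end{equation}
Hence $t_{2k}\leq2t_k+Ct_k^{1-\kappa}$. The solution of $z_{j+1}=2z_j+Cz_j^{1-\kappa}$, $z_0=t_1$, satisfies $z_j\geq2^j$, so $z_{j+1}\leq2z_j(1+C2^{-\kappa j})$ and $z_j\lesssim2^j$. Therefore $t_k\lesssim k$, and the error in \eqref{e.cocycle} is $O(k^{1-\kappa})$.

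If $k$ and $l$ are powers of $2$, successive doublings give
$$\Big\|\frac{T_{kl}}{kl}-\frac1l\sum_{i<l}\frac{T_k}k\circ f^{ik}\Big\|\lesssim k^{-\kappa}.$$
As $l\to\infty$, the average tends uniformly to a constant, because $f^k$ is uniquely ergodic. This constant is $O(k^{-\kappa})$, because $D^rf^{kl}$ has zero integral and so vanishes somewhere. As $k$ is arbitrary, $\|T_{2^j}\|=o(2^j)$. Using \eqref{e.cocycle} along the binary expansion of $i$, we get $\|T_i\|\leq\sum_{2^j\leq i}(\|T_{2^j}\|+C2^{j(1-\kappa)})=o(i)$. This proves the claim.

Now consider Herman's averages $h_k=\frac1k\sum_{i<k}f^i$. They satisfy $Dh_k\asymp1$ and
$$h_kfh_k^{-1}=\id+\tfrac1k(f^k-\id)\circ h_k^{-1}.$$
For $1\leq j\leq r$, the $j$-th derivatives of $f^k$ and $h_k$ are $O(t_k^{(j-1)/(r-1)})$. By the chain rule, the same holds for $h_k^{-1}$ and for $(f^k-\id)\circ h_k^{-1}$. So the derivatives of orders $1,\dots,r$ of $h_kfh_k^{-1}-R_\alpha$ are $O(t_k/k)=o(1)$. This function vanishes somewhere, hence tends to $0$ in $C^r$.
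\end{proof}

\section{Proof of the non-density result}\label{s.main}

From now on $r\geq3$ and $s=r-1$. In this section we prove Theorem~\ref{t.Cr}(b) assuming two propositions, which are established in Sections~\ref{s.upper} and \ref{s.pert}. Let
$$\cB=\{g\in F^r_\alpha,\ \|g-R_\alpha\|_r\leq\tfrac12\}.$$

\begin{prop}\label{p.upper}
There are positive constants $n_*,b,C_0$, depending only on $r$, with the following property. Let $g\in\cB$, $x\in S^1$ and $n_*\leq n\leq k$. Suppose that $G_n(g,x)\leq\Gamma$, that $\Gamma B_i\leq b$ for $n\leq i<k$, and that $\Gamma B_k>b$. Then
$$G_{k+1}(g,x)\leq C_0\,\Gamma\,(\Gamma B_k)^{s-1}.$$
\end{prop}

\begin{prop}\label{p.lower}
There are $c_0,\delta_*>0$, depending only on $r$, with the following property. Let $f\in F^r_\alpha$ with $\Var\log Df\leq1$, let $n\geq3$ and $0<\delta\leq\delta_*$. Then there is $\tilde f\in F^r_\alpha$ such that $\|\tilde f-f\|_r\leq\delta$, $\tilde f^j(0)=f^j(0)$ for $0\leq j\leq q_{n+1}$, and
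$$G_{n+1}(\tilde f,0)\geq c_0\,G_n(f,0)\,\big(\delta\,G_n(f,0)B_n\big)^{s-1}.$$
\end{prop}

We shall use the following remark. If $\Var\log Df\leq1$, then $e^{-1}\leq Df\leq e$ and $\int|D^2f|\leq e$. Hence, for $\|\psi\|_2$ small,
\begin{equation}\label{e.var}
\Var\log D(f+\psi)\leq\Var\log Df+C\|\psi\|_2,
\end{equation}
with an absolute constant $C$.

\begin{proof}[Proof of Theorem~\ref{t.Cr}(b)]
By the best approximation property, the hypothesis gives $\liminf q_n^s\alpha_n<\infty$. Since $B_{n-1}\geq(2q_n)^{-s}/\alpha_n$, we have $\limsup B_n>0$. Fix $\Gamma_0\geq2$ such that $\Gamma_0B_n>b$ for infinitely many $n$. We may enlarge $C_0$ so that $C_0b^{s-1}\geq1$.

Put $\Lambda_j=2^j\Lambda_0$ and $\delta_j=\Lambda_j^{-1/2}$. We take $\Lambda_0$ so large that $\delta_0\leq\delta_*$, that perturbations of total size $\sum\delta_j$ add at most $\frac12$ in \eqref{e.var}, and that
\begin{equation}\label{e.gain}
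c_0\Lambda_j^s\delta_j^{s-1}=c_0\Lambda_j^{(s+1)/2}\geq C_0\Lambda_{j+1}\qquad\text{for all }j.
\end{equation}
This is possible because $s\geq2$.

\emph{The initial diffeomorphism.} Choose a smooth diffeomorphism $H_0$ with $\int_0^1(DH_0)^s>\Lambda_0\Gamma_0$. Put $H(y)=H_0(q_my)/q_m$ and $f_0=HR_\alpha H^{-1}$. Then
$$\Var\log Df_0\leq q_m\alpha_m\|D^2\log DH_0\|,$$
which is at most $\frac12$ for a suitable $m$. As $n\to\infty$, $G_n(f_0,0)$ tends to $\int_0^1(DH)^s=\int_0^1(DH_0)^s$. We fix $n_0\geq n_*$ with $G_{n_0}(f_0,0)\geq\Lambda_0\Gamma_0$.

\emph{The bound near the rotation.} Given $n_j$ and $\Gamma_j$, let $k_j$ be the least $k\geq n_j$ with $\Gamma_jB_k>b$, and set
$$n_{j+1}=k_j+1,\qquad\Gamma_{j+1}=C_0\Gamma_j(\Gamma_jB_{k_j})^{s-1}.$$
The $\Gamma_j$ are nondecreasing, so $k_j$ always exists. Since $G_{n_0}(R_\alpha,x)=1$, there is a neighborhood $\mathcal U\subset\cB$ of $R_\alpha$ in $F^r_\alpha$ on which $G_{n_0}(g,x)\leq\Gamma_0$ for all $x$. Proposition~\ref{p.upper} gives
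\begin{equation}\label{e.envelope}
G_{n_j}(g,x)\leq\Gamma_j\qquad\text{for all }g\in\mathcal U,\ x\in S^1,\ j\geq0.
\end{equation}

\emph{The construction.} Suppose that $G_{n_j}(f_j,0)\geq\Lambda_j\Gamma_j$. By monotonicity the same bound holds for $G_{k_j}(f_j,0)$. Let $f_{j+1}$ be given by Proposition~\ref{p.lower} applied to $f_j$, $k_j$ and $\delta_j$. By \eqref{e.gain},
$$G_{n_{j+1}}(f_{j+1},0)\geq c_0\Lambda_j^s\delta_j^{s-1}\,\Gamma_j(\Gamma_jB_{k_j})^{s-1}\geq\Lambda_{j+1}\Gamma_{j+1}.$$
By \eqref{e.var}, $\Var\log Df_{j+1}\leq1$, so the induction continues.

The $f_j$ converge in $C^r$ to some $f\in F^r_\alpha$. The perturbations applied to $f_j,f_{j+1},\dots$ do not move the points defining $\xi_{n_j}(0)$. Hence $G_{n_j}(f,0)\geq\Lambda_j\Gamma_j$ for every $j$. As $\Lambda_j\to\infty$, \eqref{e.inv} and \eqref{e.envelope} show that no element of $\mathcal U$ is $C^1$-conjugate to $f$.
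\end{proof}

\section{Growth of the energy near the rotation}\label{s.upper}

The aim of this section is to prove Proposition~\ref{p.upper}. We fix $g\in\cB$ and a point $x_0$. The quantities $m_n,\xi_n,U_n,A_n,G_n$ refer to $g$ and $x_0$, and we put
$$\eps_n=M_n^{1/2},\qquad d_n=m_{n+1}/m_n.$$
Since $\Var\log Dg\leq1$, all the constants depend only on $r$. By Lemma~\ref{l.denjoy} and \eqref{e.AG},
$$\sum_{j\geq n}\eps_j\lesssim\eps_n\lesssim\lambda^{n/2},\qquad A_n\lesssim\eps_n^2.$$
We assume $n\geq n_*$, where $n_*$ depends only on $r$ and will be increased finitely many times.

\subsection{Distortion}

The following estimates are due to Yoccoz \cite{Yo1}. We recall the proof because we need uniform constants.

\begin{lemm}\label{l.yoccoz}
For $0\leq k\leq q_{n+1}$ one has $|\cN g^k|\lesssim\eps_n/m_n$. Moreover $|Dm_n|=|Dg^{q_n}-1|\lesssim\eps_n$.
\end{lemm}

\begin{proof}
Let $z$ minimize $m_n$. For $k\leq2q_{n+1}$, the chain rule and Lemma~\ref{l.denjoy} give $|\cS g^k|\lesssim\sum_{i<k}(Dg^i)^2\lesssim M_n/m_n^2$. Evaluating at a maximum of $|\cN g^k|$, we find $\|\cN g^k\|^2\leq2\|\cS g^k\|\lesssim M_n/m_n(z)^2$.

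Any $x$ can be written $g^j(y)$ with $y\in\hat I_n(z)$ and $0\leq j<q_{n+1}$. The first assertion follows from
$$\cN g^k(x)Dg^j(y)=\cN g^{k+j}(y)-\cN g^j(y),\qquad Dg^j(y)\asymp m_n(x)/m_n(z).$$
Since $Dg^{q_n}(z)=1$, it implies $\log Dg^{q_n}(y)=O(\eps_n)$. Finally
$$\log Dg^{q_n}(x)=\log Dg^{q_n}(y)+\log Dg^j(g^{q_n}y)-\log Dg^j(y)=O(\eps_n).\qedhere$$
\end{proof}

Consequently, if $|y-x|\lesssim m_n(x)$ and $0\leq k\leq q_{n+1}$, each of the ratios
\begin{equation}\label{e.ratios}
\frac{m_n(y)}{m_n(x)},\qquad\frac{Dg^k(y)}{Dg^k(x)},\qquad\frac{m_n(g^kx)}{Dg^k(x)m_n(x)},\qquad\frac{d_n(g^kx)}{d_n(x)}
\end{equation}
equals $1+O(\eps_n)$.

\subsection{Comparing two consecutive scales}

Write $q=q_{n+1}$, $x_k=g^k(x_0)$, $\ell_k=m_n(x_k)$ and $Y_k=[x_k-8r\ell_k,x_k+8r\ell_k]$. Given numbers $c_k\in[-1,1]$, consider the polynomials
$$P_k(z)=\sum_{i=0}^{r-1}\frac{D^ig(x_k)}{i!}(z-x_k)^i+\frac{c_k}{r!}(z-x_k)^r$$
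and the total error
$$E=\sum_{k=0}^{q-1}\frac1{\ell_k}\sup_{Y_k}|g-P_k|.$$

\begin{lemm}\label{l.key}
For any choice of the $c_k$, one has $\|d_n-\theta_n\|\lesssim E+\eps_n(A_n+\theta_n)$.
\end{lemm}

This refines the inequality of \cite{Yo1} between consecutive scales. The resulting exponent is the one that appears in \cite{KO1}.

\begin{proof}
Let $Q_0=\id$ and $Q_k=P_{k-1}\circ\dots\circ P_0$. As $r\geq3$, the maps $Q_k$ and $g^k$ have the same $2$-jet at $x_0$.

\begin{clai}
There is $c\in(0,1]$, depending only on $r$, such that $|DQ_k/Dg^k(x_0)-1|\leq\frac12$ on the complex disc $\Omega=\{|z-x_0|\leq c\ell_0/\eps_n\}$, for $0\leq k\leq q$.
\end{clai}

Assume this for all $i<k$. On $\Omega$ we then have $|Q_i-x_i|\leq2\ell_i/\eps_n\leq2\eps_n$. At such points $DP_i$ does not vanish and $|\cS P_i|\lesssim1$. Thus $DQ_k$ does not vanish on $\Omega$, and there
$$|\cS Q_k|\lesssim\sum_{i<k}|DQ_i|^2\lesssim\eps_n^2/\ell_0^2.$$
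Lemma~\ref{l.yoccoz} gives $|\cN Q_k(x_0)|\leq C\eps_n/\ell_0$. These constants do not depend on $c$ or $k$. Integrating $D\cN Q_k=\cS Q_k+\frac12(\cN Q_k)^2$ along the radii of $\Omega$, we get $|\cN Q_k|\leq2C\eps_n/\ell_0$ on $\Omega$ if $c$ is small. A second integration proves the claim.

Let $Y=[x_0-4r\ell_0,x_0+4r\ell_0]$. By Cauchy's inequalities, and since $\eps_n^{2r-2}=M_n^s\lesssim A_n$,
\begin{equation}\label{e.cauchy}
|D^{2r}Q_q|\lesssim(\eps_n/\ell_0)^{2r-1}\lesssim\eps_nA_n\ell_0^{1-2r}\qquad\text{on }Y.
\end{equation}
For $y\in Y$, the claim and \eqref{e.ratios} show that $Q_k(y)\in Y_k$. So $g(Q_ky)$ and $P_k(Q_ky)=Q_{k+1}(y)$ are both at distance $O(\ell_{k+1})$ from $x_{k+1}$. Between these two points, $Dg^{q-k-1}\asymp\ell_q/\ell_{k+1}\asymp\ell_0/\ell_k$. Therefore
\begin{equation}\label{e.shadow}
|g^q(y)-Q_q(y)|\leq\sum_{k<q}\big|g^{q-k-1}(g(Q_ky))-g^{q-k-1}(P_k(Q_ky))\big|\lesssim\ell_0E.
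\end{equation}

We have $m_{n+1}=\sigma(g^q-\id-p_{n+1})$ for a sign $\sigma$. Put
$$u=\sigma(Q_q-\id-p_{n+1})-m_{n+1}(x_0).$$
The $2r$ points $y_j=g^{jq_n}(x_0)-jp_n$, $0\leq j<2r$, lie in $Y$ at mutual distances $\gtrsim\ell_0$. By Lemma~\ref{l.yoccoz}, $m_{n+1}(y_j)=m_{n+1}(x_0)(1+O(\eps_n))$. Hence \eqref{e.shadow} gives $|u(y_j)|\lesssim\ell_0(E+\eps_nd_n(x_0))$. Lagrange interpolation at these points, with the remainder bounded by \eqref{e.cauchy}, yields
$$|u|\lesssim\ell_0\big(E+\eps_nd_n(x_0)+\eps_nA_n\big)\qquad\text{on }Y.$$
Using \eqref{e.shadow} and \eqref{e.ratios} again, we obtain on $Y$
$$|d_n-d_n(x_0)|\lesssim E+\eps_nd_n(x_0)+\eps_nA_n.$$
The arcs $g^k(Y)$, $0\leq k<q$, cover the circle, so by \eqref{e.ratios} this bound holds everywhere.

Finally $\int(m_{n+1}-\theta_nm_n)d\mu=0$, so $d_n$ takes the value $\theta_n$. For $n_*$ large this gives $d_n(x_0)\lesssim\theta_n+E+\eps_nA_n$, and the lemma follows.
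\end{proof}

The choice $c_k=0$ gives $E\lesssim\sum\ell_k^s\asymp A_n$, whence
\begin{equation}\label{e.d}
\|d_n-\theta_n\|\lesssim A_n+\eps_n\theta_n.
\end{equation}
Since $G_n\asymp\int(m_n/\alpha_n)^{s-1}$, we deduce
\begin{equation}\label{e.step}
G_{n+1}\lesssim G_n(1+A_n/\theta_n)^{s-1}.
\end{equation}
It also follows from \eqref{e.d} that $(1+d_n)/(1+\theta_n)=1+O(\eps_n)$. By \eqref{e.ratios}, on both kinds of atoms of $\xi_n$ we therefore have
\begin{equation}\label{e.U}
U_n=\frac{m_n}{\alpha_n}\big(1+O(\eps_n)\big).
\end{equation}
Thus $U_{n+1}/U_n=(d_n/\theta_n)(1+O(\eps_n))$. If $A_n\leq\theta_n$, Lemma~\ref{l.key} gives, for any choice of the $c_k$,
\begin{equation}\label{e.UU}
\|U_{n+1}/U_n-1\|\lesssim E/\theta_n+\eps_n.
\end{equation}

\subsection{Long sequences of moderate scales}

Estimate \eqref{e.step} loses a constant at every step, so it cannot be iterated over the arbitrarily many scales that separate two good approximations of $\alpha$. The next lemma removes this loss. Its proof uses the orthogonality of martingale differences of $D^rg$. Katznelson and Ornstein \cite{KO2} used martingales on dynamical partitions in a similar spirit.

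\begin{lemm}\label{l.mart}
There are $\omega\in(0,1]$ and $C_1\geq1$, depending only on $r$, such that if $n_*\leq n'\leq n''$ and $A_n\leq\omega\theta_n$ for $n'\leq n<n''$, then $G_{n''}\leq C_1G_{n'}$.
\end{lemm}

\begin{proof}
The implicit constants below do not depend on $\omega$. Call $n\in[n',n'')$ \emph{critical} if $\theta_n\leq\eps_n$. If $n$ is not critical, then $A_n/\theta_n\lesssim\eps_n$, and \eqref{e.UU} with $c_k=0$ gives $U_{n+1}/U_n=1+O(\eps_n)$. These errors are summable, so we may assume that there are critical indices $j_1<\dots<j_p$, and we have $G_{j_1}\lesssim G_{n'}$.

Put $j_{p+1}=n''$, and write $\xi_{(i)},U_{(i)},G_{(i)},\eps_{(i)}$ for the objects of level $j_i$. Let
$$\tau_i=\|U_{(i)}/U_{(i+1)}-1\|.$$
By \eqref{e.UU} and the bound on noncritical scales,
\begin{equation}\label{e.tau}
\tau_i\lesssim E/\theta_{j_i}+\eps_{(i)},
\end{equation}
where $E$ is computed at level $j_i$ with any choice of the $c_k$. Taking $c_k=0$, we see that $\tau_i\lesssim\omega+\eps_{(i)}$. We may thus assume $\tau_i\leq\frac12$. In particular $U_{(i)}\asymp U_{(i+1)}$ and $G_{(i)}\asymp G_{(i+1)}$.

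Let $X_i$ be the function equal, on each atom of $\xi_{(i)}$, to the Lebesgue mean of $D^rg$ on that atom. Then $|X_i|\leq1$. Define $\eta_i\geq0$ by
$$\eta_i^2=\frac1{G_{(i)}}\int(X_{i+1}-X_i)^2\,U_{(i)}^{s-1}\,dx.$$

\begin{clai}
For $2\leq i\leq p$, one has $\tau_i\lesssim\omega(\eta_i+\eta_{i-1})+\eps_{(i-1)}$.
\end{clai}

Let $n=j_i$, and let $c_k$ be the value of $X_{i-1}$ just to the right of $x_k$. For $y\in Y_k$,
$$g(y)-P_k(y)=\frac1{s!}\int_{x_k}^y(y-t)^s\big(D^rg(t)-c_k\big)dt.$$
We write $D^rg-c_k$ as the sum of the three terms below, and bound their contributions to $E$. Note that each point belongs to $O(1)$ of the arcs $Y_k$, because $m_n\asymp\ell_k$ on $Y_k$ and the arcs $I_n(x_k)$ have disjoint interiors.

\begin{itemize}
\item \emph{The term $D^rg-X_{i+1}$.} It has zero mean on each atom of $\xi_{(i+1)}$. This partition refines $\xi_{n+1}$, and $d_n\lesssim\theta_n\leq\eps_n$ by \eqref{e.d}. So its atoms meeting $Y_k$ have length $O(\eps_n\ell_k)$, and the primitive of this term vanishing at $x_k$ is $O(\eps_n\ell_k)$ on $Y_k$. After an integration by parts, the contribution is $\lesssim\eps_n\sum\ell_k^s\lesssim\eps_nA_n$.

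\item \emph{The term $X_{i+1}-X_{i-1}$.} Its contribution is at most a constant times
$$\sum_k\ell_k^{s-1}\int_{Y_k}|X_{i+1}-X_{i-1}|\lesssim\alpha_n^{s-1}\int|X_{i+1}-X_{i-1}|\,U_{(i)}^{s-1}\lesssim A_n(\eta_i+\eta_{i-1}).$$
Here we used \eqref{e.U}, the Cauchy--Schwarz inequality and \eqref{e.AG}.

\item \emph{The term $X_{i-1}-c_k$.} It vanishes on $Y_k$ unless $Y_k$ contains the left endpoint of an atom $J\in\xi_{(i-1)}$. Each $J$ accounts for $O(1)$ values of $k$, and for these $\ell_k\asymp\alpha_nU_{(i-1)}(J)$. The contribution is at most a constant times
$$\alpha_n^s\sum_{J\in\xi_{(i-1)}}U_{(i-1)}(J)^s\asymp\frac{\alpha_n^s\,G_{(i-1)}}{\alpha_{j_{i-1}}}\asymp A_n\frac{\alpha_n}{\alpha_{j_{i-1}}}\leq A_n\theta_{j_{i-1}}\leq A_n\eps_{(i-1)}.$$
\end{itemize}
Thus $E\lesssim A_n(\eta_i+\eta_{i-1}+\eps_{(i-1)})$. As $A_n\leq\omega\theta_n$, the claim follows from \eqref{e.tau}.

Consider now
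$$Z_i=\int U_{(i)}^{s-1}(2-X_i^2)\,dx,\qquad\text{so that }G_{(i)}\leq Z_i\leq2G_{(i)}.$$
Write $U_{(i)}/U_{(i+1)}=1+t$ and $X_{i+1}=X_i+\Delta$. Both $t$ and $\Delta$ have zero Lebesgue mean on each atom $J$ of $\xi_{(i)}$. For $t$, this is because $\int_JU_{(i+1)}^{-1}dx=\mu(J)$. Since $|t|\leq\frac12$ and $|\Delta|\leq2$,
\begin{align*}
(1+t)^{1-s}\big(2-(X_i+\Delta)^2\big)={}&2-X_i^2+(1-s)(2-X_i^2)t-2X_i\Delta\\
&-\Delta^2+O(t^2+|t\Delta|).
\end{align*}
The second line is at most $-\frac12\Delta^2+Ct^2$. We multiply by $U_{(i)}^{s-1}$ and integrate. The terms linear in $t$ and $\Delta$ disappear, leaving $Z_{i+1}-Z_i\leq G_{(i)}(-\frac12\eta_i^2+C\tau_i^2)$. Hence
$$\log(Z_{i+1}/Z_i)\leq-\tfrac14\eta_i^2+C\tau_i^2.$$
By the claim, $\sum_{i=1}^p\tau_i^2\lesssim1+\omega^2\sum_{i=1}^p\eta_i^2$. For $\omega$ small enough, summing over $i$ gives $Z_{p+1}\lesssim Z_1$. Therefore $G_{n''}\lesssim G_{j_1}\lesssim G_{n'}$.
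\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.upper}]
By \eqref{e.AG} there is $C_2$ with $A_i/\theta_i\leq C_2G_iB_i$. Put $b=\omega/(C_1C_2)$. If $n\leq i<k$ and $G_i\leq C_1\Gamma$, then $A_i\leq\omega\theta_i$. By induction and Lemma~\ref{l.mart}, we get $G_i\leq C_1\Gamma$ for all $n\leq i\leq k$. Then \eqref{e.step} gives $G_{k+1}\lesssim\Gamma(1+\Gamma B_k)^{s-1}$, and we conclude because $\Gamma B_k>b$.
\end{proof}

\section{Perturbations}\label{s.pert}

It remains to prove Proposition~\ref{p.lower}. We push points forward on one half of $I_n(0)$ and of its iterates, and backward on the other half in order to restore the rotation number. The constants depend only on $r$.

\begin{proof}[Proof of Proposition~\ref{p.lower}]
Write $q=q_{n+1}$, $p=p_{n+1}$, $I=I_n(0)$ and $A=A_n(f,0)\leq1$. We assume $\alpha>p/q$; in the other case one reverses the signs of the perturbation and of the displacements. Then $F=f^q-p$ satisfies $F-\id=m_{n+1}>0$.

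Fix a smooth function $\chi$, positive on $(0,1)$ and zero elsewhere, with $\|\chi\|_r\leq1$. For an arc $W=[a,a+|W|]$, put $\chi_W(x)=|W|^r\chi((x-a)/|W|)$, regarded as a function on the circle. Then $\|\chi_W\|_r\leq1$. Let $W_+$ and $W_-$ be the two halves of $I$, and define for $t\in[0,1]$
$$f_t=f+\delta\sum_{k=0}^{q-1}\big(\chi_{f^kW_+}-t\,\chi_{f^kW_-}\big),\qquad F_t=f_t^q-p.$$
The arcs $f^kW_\pm$ have disjoint interiors, so $\|f_t-f\|_r\leq\delta$. For $\delta_*$ small, $f_t$ is a diffeomorphism, and $\Var\log Df_t\leq2$ by \eqref{e.var}. It maps $f^kW_\pm$ onto $f^{k+1}W_\pm$ for $k<q$, and $f_t^j(0)=f^j(0)$ for $0\leq j\leq q$.

Let $W'_\pm$ be the middle third of $W_\pm$.

\begin{clai}
There is $c_1>0$ such that $F_t\geq F+c_1\delta A|I|$ on $W'_+$ for all $t$, and $F_1\leq F-c_1\delta A|I|$ on $W'_-$.
\end{clai}

On $W_+$ we have $F_t=F\circ\Psi_{q-1}\circ\dots\circ\Psi_0$, where $\Psi_k=f^{-(k+1)}f_tf^k$ preserves $W_+$ and satisfies $\Psi_k\geq\id$. Suppose that $x\in W_+$ is at distance at least $|W_+|/6$ from the endpoints. By bounded distortion, $\chi_{f^kW_+}(f^kx)\gtrsim|f^kI|^r$, and $Df^{k+1}\asymp|f^kI|/|I|$ on $I$. Hence
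$$\Psi_k(x)-x\gtrsim\delta\,|f^kI|^s|I|.$$
Under the successive $\Psi_k$, a point of $W'_+$ either moves by at least $|W_+|/6$, or undergoes all these displacements. Since $\sum_k|f^kI|^s\asymp A$ and $\delta A\leq1$, its total displacement is $\gtrsim\delta A|I|$ in both cases. As $DF\geq e^{-1}$, the first inequality follows. The second is proved in the same way.

We now choose $\tilde f$ and an interval $W'$.
\begin{itemize}
\item If $m_{n+1}\geq c_1\delta A|I|$ on all of $W'_-$, take $\tilde f=f$ and $W'=W'_-$.
\item Otherwise $F_1(x)<x$ at some point, so $\rho(f_1)\leq p/q<\alpha$. On the other hand $f_0\geq f$, so $\rho(f_0)\geq\alpha$. By continuity there is $t$ with $\rho(f_t)=\alpha$. Take $\tilde f=f_t$ and $W'=W'_+$.
\end{itemize}
In both cases $\tilde f\in F^r_\alpha$, and its function $\tilde m_{n+1}$ is at least $c_1\delta A|I|$ on $W'$.

We apply Lemma~\ref{l.denjoy} to $\tilde f$. For $k<q$, the arc $\tilde f^kW'\subset f^kI$ has length $\asymp|f^kI|$, and on it $\tilde m_{n+1}\gtrsim\delta A|f^kI|$. Therefore
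$$A_{n+1}(\tilde f,0)\asymp\int\tilde m_{n+1}^{s-1}\,dx\gtrsim(\delta A)^{s-1}\sum_{k<q}|f^kI|^s\asymp(\delta A)^{s-1}A.$$
By \eqref{e.AG}, this gives
$$G_{n+1}(\tilde f,0)\gtrsim G_n(f,0)\,(\delta A/\theta_n)^{s-1}\asymp G_n(f,0)\,\big(\delta\,G_n(f,0)B_n\big)^{s-1}.$$
This proves the proposition and completes the proof of Theorem~\ref{t.Cr}.
\end{proof}

\end{document}
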